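\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EV}{\mathbb E}
\newcommand{\QQ}{\mathbb Q}
\newcommand{\cL}{\mathcal L}
\newcommand{\sG}{\mathsf G}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fc}{\mathfrak c}
\newcommand{\bff}{\mathbf f}
\newcommand{\bg}{\mathbf g}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\Diff}{Diff}
\DeclareMathOperator{\Haar}{Haar}
\DeclareMathOperator{\Lip}{Lip}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{conj}{Conjecture}
\theoremstyle{definition}
\newtheorem{defi}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Density of stable ergodicity for pairs]{Density of stable ergodicity for pairs of volume preserving diffeomorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

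\begin{abstract}
Let $M$ be a closed connected manifold of dimension at least two, and let $m\ge2$ and $1\le r\le\infty$. We prove that a $C^1$ open and $C^r$ dense set of $m$-tuples of $C^r$ volume preserving diffeomorphisms of $M$ is expanding on average, ergodic and exponentially mixing. This settles conjectures of Dolgopyat--Krikorian, Koropecki--Nassiri and DeWitt--Dolgopyat. One ingredient is a new criterion: every $C^1$ volume preserving system which is coexpanding on average is ergodic. We also show that a $C^r$ generic tuple acts minimally and has the volume as its only stationary measure.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Throughout, $M$ is a closed connected smooth Riemannian manifold of dimension $d\ge2$, and its volume $\mu$ has total mass one. For $r\in[1,\infty]$ we write $\Diff^r(M,\mu)$ for the space of $C^r$ diffeomorphisms preserving $\mu$. Non-integer values of $r$ refer to H\"older classes.

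\begin{defi}
An \emph{iterated function system} (IFS) is a tuple $\bff=(f_1,\dots,f_m)$ in $\Diff^1(M,\mu)^m$. It is \emph{ergodic} if every Borel set which all the $f_i$ preserve modulo null sets has measure $0$ or $1$. It is \emph{transitive} (resp.\ \emph{minimal}) if some orbit (resp.\ every orbit) of the semigroup it generates is dense. It is \emph{$C^r$ stably ergodic} if it has a neighbourhood in $\Diff^r(M,\mu)^m$ consisting of ergodic systems.
\end{defi}

Ergodicity implies transitivity. For a word $w=w_1\cdots w_n$ in the letters $1,\dots,m$, put $f_w=f_{w_n}\circ\dots\circ f_{w_1}$. We denote by $\PP_n$ the uniform probability on these words, by $\EV_n$ its expectation, and by
$\cL\phi=\frac1m\sum_i\phi\circ f_i$
the Markov operator. We say that $\cL$ has a \emph{spectral gap} on a space of functions if $\cL^n$ converges to $\phi\mapsto\int\phi\,d\mu$ exponentially fast in operator norm.

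\begin{defi}
Let $1\le k\le d-1$. An IFS is \emph{$k$-expanding} (on average) if there is $n\ge1$ such that
\[
\EV_n\log|{\wedge^k}Df_w(x)v|>0\qquad\text{for all $x\in M$ and all unit }v\in\wedge^kT_xM .
\]
It is \emph{coexpanding} if there is $n\geq 1$ such that $\EV_n\log|Df_w(x)^{-*}\xi|>0$ for all $x$ and all unit $\xi\in T_x^*M$. Here $A^{-*}=(A^*)^{-1}$.
\end{defi}

These conditions are $C^1$ open, by compactness. Since the volume is preserved, coexpanding is the same as $(d-1)$-expanding.

Three conjectures predict that two maps already provide enough randomness for good ergodic behaviour.

\begin{conj}[Dolgopyat--Krikorian \cite{DK}]\label{c1}
For $m\ge2$ and $r$ large, the $C^r$ stably ergodic systems are dense in $\Diff^r(M,\mu)^m$.
\end{conj}

\begin{conj}[Koropecki--Nassiri \cite{KN}]\label{c2}
For $r\in\N\cup\{\infty\}$, the transitive pairs are residual in $\Diff^r(M,\mu)^2$.
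\end{conj}

\begin{conj}[DeWitt--Dolgopyat \cite{DD}]\label{c3}
For $r\ge1$, the $1$-expanding pairs are open and dense in $\Diff^r(M,\mu)^2$.
\end{conj}

Conjecture \ref{c2} was proved for orientable surfaces in \cite{KN}. Dolgopyat and Krikorian \cite{DK} proved that topological generators of $SO(d+1)$ are stably ergodic on $S^d$ for even $d$. Zhang \cite{Z} obtained stable transitivity for all $d$, and DeWitt, Dolgopyat and Zhang \cite{DDZ} recently obtained stable ergodicity for all $d$. On a general manifold, Zhang \cite[Theorem 4]{Z} proved the following. Let $r\geq2$, and let $g\in\Diff^r(M,\mu)$ have a uniformly dominated splitting, one of whose bundles is H\"older with exponent larger than $d/(d+1)$. If $K$ is large, then $(g,f_1,\dots,f_K)$ is transitive for a $C^1$ open and $C^r$ dense set of $(f_1,\dots,f_K)$.

Expansion on average is weak-$*$ dense among driving measures \cite{Po,ES}, and so is stable exponential mixing \cite{DD}, but these approximations give no bound on the number of maps. For a fixed number $m\ge3$ of maps, \cite{DD} proves density of stable exponential mixing near the isometries of an isotropic manifold. Among ergodic systems, the extremal Lyapunov exponents of $\mu$ are generically nonzero \cite{BM}. To our knowledge, Conjectures \ref{c1} and \ref{c3} have remained open for $r\ge2$ on every manifold, and Conjecture \ref{c2} for $r\ge2$ in dimensions $d\ge3$. Our main result proves all three.

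\begin{thm}\label{main}
Let $1\le r\le\infty$ and $m\ge2$. There is a $C^1$ open and $C^r$ dense set $\mathcal U\subset\Diff^r(M,\mu)^m$ such that, for every $\bff\in\mathcal U$:
\begin{enumerate}
\item $\bff$ is $k$-expanding for all $1\le k\le d-1$;
\item $\bff$ is $C^1$ stably ergodic;
\item $\cL$ has a spectral gap on the Sobolev space $H^s(M)$ for all small $s>0$, and also on $L^2(M)$ if $r\in\N\cup\{\infty\}$.
\end{enumerate}
\end{thm}

In particular, the theorem of Zhang quoted above holds for every $g$ and every $K\ge2$, with ergodicity in place of transitivity. The bounds on $m$ and $d$ are optimal. For a single map and large $r$, KAM theory gives open sets of non-transitive maps. On the circle, the tuples generating a finite group are dense.

Parts (2) and (3) come from the following criterion.

\begin{thm}\label{crit}
Every coexpanding IFS in $\Diff^1(M,\mu)^m$ is ergodic, and its Markov operator has a spectral gap on $H^s(M)$ for all small $s>0$.
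\end{thm}

For smooth coexpanding systems, DeWitt and Dolgopyat \cite{DD} proved that $\cL$ is quasi-compact on $H^s$, so that $\mu$ has finitely many ergodic components. An extension to $C^{1+\alpha}$ maps is reported in \cite{DDZ}. Ergodicity is proved in \cite{DDZ} for $C^3$ systems with a codimension one hyperbolicity gap, a condition stronger than coexpansion, by means of stable manifolds and a multilinear Kakeya estimate. Like that paper, we combine $H^s$ regularity with the transversality of contracted directions, but our argument is linear and needs no gap. The first of the two inequalities in \cite[Definition 8]{Z} already implies coexpansion, so Theorem \ref{crit} also strengthens the criterion of \cite{Z}.

The proof also controls every starting point.

\begin{thm}\label{min}
Let $1\le r\le\infty$ and $m\ge2$. For $\bff$ in a residual subset of $\Diff^r(M,\mu)^m$, we have $\cL^n\phi\to\int\phi\,d\mu$ uniformly for every continuous $\phi$. In particular $\bff$ is minimal, and $\mu$ is its only stationary measure.
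\end{thm}

Stationary measures are classified in \cite{BEFR} for expanding systems in the absence of zero exponents, and in \cite{BZ} under gap and pinching conditions. We do not know whether the set in Theorem \ref{min} can be taken open.

To prove the density of expansion, we perturb the maps independently in small cells of all dyadic sizes. Suppose that the trajectory of a word visits some cell exactly once. Because the volume is preserved, the $1$-jet of the word then has a bounded density with respect to Haar measure, however large the derivatives along the trajectory are. We show that almost surely most trajectories have such a cell, and deduce that jets do not concentrate at a certain exponentially small scale. This excludes slowly growing vectors. Together with the invariance principle, it also excludes stationary measures whose exponents all vanish.

Transversality by random perturbation and a union bound over a net goes back to Tsujii \cite{Ts} and is used in \cite{Z}. Infinite products of small perturbations are used in \cite{KH}. Lemma \ref{tangle} is a metric analogue of the tangle-free property of random graphs \cite{Bo}. Extracting vector fields from group elements close to the identity is a familiar idea in the study of non-discrete groups of diffeomorphisms, see \cite{Gh}. The passage from almost full dimension to equidistribution in Theorem \ref{min} is as in \cite{BZ}.

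\subsection{Plan of the paper}
Section \ref{s2} fixes the notation and recalls the invariance principle. Section \ref{s3} proves Theorem \ref{crit} and is independent of the later sections. In Section \ref{s4} we construct the random perturbation and show that its trajectories are well separated. In Section \ref{s5} we deduce non-concentration of jets and expansion. Theorems \ref{main} and \ref{min} are proved in Section \ref{s6}.

\section{Preliminary}\label{s2}

The letters $C,c$ denote positive constants which may change from line to line. We write $B(x,t)$ for balls in $M$, and $B_t$ for the ball of radius $t$ about the origin of a Euclidean space.

\subsection{Random dynamics}
We also use words in the letters $i^{\pm1}$, with $f_{i^{-1}}=f_i^{-1}$. A word without inverse letters is \emph{positive}. Words are read from left to right, so $f_{ww'}=f_{w'}\circ f_w$. The \emph{trajectory} of $w$ from $x$ consists of the points $x_0=x$ and $x_t=f_{w_t}(x_{t-1})$.

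A probability measure $\nu$ on $M$, or on a bundle on which the derivatives act, is \emph{stationary} if $\nu=\frac1m\sum_i(f_i)_*\nu$. An ergodic stationary measure $\nu$ on $M$ has Lyapunov exponents $\lambda_1\ge\dots\ge\lambda_d$. Their sum is zero, and
\begin{equation}\label{lyap}
\lim_{n\to\infty}\frac1n\int\EV_n\log\|{\wedge^k}Df_w(x)\|\,d\nu(x)=\lambda_1+\dots+\lambda_k .
\end{equation}
If the exponents are not all zero, this limit is positive for $1\le k\le d-1$.

\begin{thm}[Invariance principle]\label{IP}
Let $\bff$ be a $C^{1+\alpha}$ IFS, and let $\nu$ be an ergodic stationary measure whose exponents all vanish. Then the projectivised tangent bundle carries a probability measure $\hat\nu$ which projects to $\nu$ and is invariant under every $Df_i$.
\end{thm}

This combines two known results. First, $\nu$ is invariant under every $f_i$; see \cite{Cr} and \cite[Theorem B]{AV}. Second, if $\hat\nu$ is any stationary lift of $\nu$, its conditional measures satisfy $Df_i(x)_*\hat\nu_x=\hat\nu_{f_i(x)}$ almost everywhere, by Ledrappier's theorem \cite{Le}; see \cite[Theorem 7.2]{Vi}.

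\subsection{Charts and jets}
We fix finitely many smooth charts $\kappa:O_\kappa\to\R^d$ which send $\mu$ to Lebesgue measure and extend to neighbourhoods of $\overline{O_\kappa}$. For a small $r_0>0$, the sets $M_\kappa=\{x:B(x,r_0)\subset O_\kappa\}$ cover $M$.

Let $\sG$ be the group of affine maps $\zeta\mapsto z+S\zeta$ of $\R^d$ with $|\det S|=1$. We write its elements as $(z,S)$. It has dimension $d_*=d^2+d-1$ and a bi-invariant Haar measure $dz\,dS$. Its Lie algebra $\fg$ consists of the divergence free affine vector fields. Put $U_\delta=\exp\{X\in\fg:|X|\le\delta\}$. Then $\Haar(U_\delta)\asymp\delta^{d_*}$ for small $\delta$.

Let $\mathcal J_x$ be the set of pairs $(y,A)$, where $A:T_xM\to T_yM$ is linear and $|\det A|=1$. The \emph{jet} of $g\in\Diff^1(M,\mu)$ at $x$ is $j_xg=(g(x),Dg(x))\in\mathcal J_x$. If $x\in O_\kappa$ and $y\in O_{\kappa'}$, the \emph{coordinates} of $(y,A)$ are
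\[
\big(\kappa'(y),\,D\kappa'(y)\,A\,D\kappa(x)^{-1}\big)\in\sG .
\]

\section{From coexpansion to ergodicity}\label{s3}

In this section $\bff$ is a coexpanding $C^1$ IFS, and $L\geq2$ bounds the Lipschitz constants of the $f_i^{\pm1}$. When the point $x$ is understood we write $A_w=Df_w(x)$.

Let $n_0$ be given by coexpansion. Expanding the exponential shows that, for all small $s\in(0,\frac12)$, the supremum of $\EV_{n_0}|A_w^{-*}\xi|^{-2s}$ over all $x$ and unit $\xi$ is less than $1$. This supremum is submultiplicative in the length, as in \cite[Lemma 1]{Z}. Hence for some $c_*>0$,
\begin{equation}\label{mom}
\EV_n|A_w^{-*}\xi|^{-2s}\le Ce^{-c_*n}|\xi|^{-2s}\qquad(n\ge1,\ x\in M,\ \xi\ne0).
\end{equation}
Fix such an $s$. We write $\|\cdot\|$ for the $L^2$ norm and give $H^s$ the norm $\|\phi\|+[\phi]$, where
\[
[\phi]^2=\iint\frac{|\phi(x)-\phi(y)|^2}{d(x,y)^{d+2s}}\,d\mu(x)\,d\mu(y).
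\]
The same seminorm on $\R^d$ satisfies $[\psi]^2=c_{d,s}\int|\xi|^{2s}|\hat\psi(\xi)|^2d\xi$.

Since the derivatives are uniformly continuous, for each $n$ there is $\eps_n>0$ with the following property. For every $x$ and every positive word $w$ of length $n$, the maps
\begin{equation}\label{psi}
\exp_x\text{ on }B_{2\eps_n}\qquad\text{and}\qquad \Psi_w=f_w\circ\exp_x\circ A_w^{-1}\text{ on }A_w(B_{2\eps_n})
\end{equation}
are $2$-bi-Lipschitz embeddings.

\subsection{A Lasota--Yorke inequality}
For smooth maps, an inequality of the following type is proved in \cite{DD} by pseudodifferential calculus.

\begin{lemma}\label{LY}
There is $C$ such that, for every $n$ and a suitable $C_n$,
\[
[\cL^n\phi]^2\le Ce^{-c_*n}[\phi]^2+C_n\|\phi\|^2\qquad(\phi\in H^s).
\]
\end{lemma}

\begin{proof}
We may assume that $\phi$ is real. Below, $C$ never depends on $n$. If $(\chi_a)$ is a finite family of Lipschitz functions with $\sum\chi_a^2=1$, then
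\[
\sum_a|\chi_a\phi(x)-\chi_a\phi(y)|^2=|\phi(x)-\phi(y)|^2+\phi(x)\phi(y)\sum_a|\chi_a(x)-\chi_a(y)|^2 .
\]
As $s<1$, this gives
\begin{equation}\label{IMS}
\Big|\sum_a[\chi_a\phi]^2-[\phi]^2\Big|\le C_\chi\|\phi\|^2 .
\end{equation}
Choose such a family with $\chi_a$ supported in $B(x_a,\eps_n)$. Fix $a$, use \eqref{psi} at $x=x_a$, and put
\[
\phi_{a,w}=(\chi_a\circ f_w^{-1})\,\phi,\qquad \psi_w=\phi_{a,w}\circ\Psi_w ,
\]
extending $\psi_w$ by zero. Then $(\chi_a\cL^n\phi)\circ\exp_{x_a}=\EV_n\,\psi_w\circ A_w$. Since $|\det A_w|=1$, the Fourier transform of this function is $\EV_n\hat\psi_w(A_w^{-*}\xi)$. By Cauchy--Schwarz and \eqref{mom},
\[
|\xi|^{2s}\big|\EV_n\hat\psi_w(A_w^{-*}\xi)\big|^2\le Ce^{-c_*n}\,\EV_n\Big(|A_w^{-*}\xi|^{2s}\,|\hat\psi_w(A_w^{-*}\xi)|^2\Big).
\]
Integrating in $\xi$ gives $[\EV_n\,\psi_w\circ A_w]^2\le Ce^{-c_*n}\EV_n[\psi_w]^2$.

For functions supported in a fixed compact part of its domain, a $2$-bi-Lipschitz embedding changes $[\,\cdot\,]^2$ by at most a factor $C$, up to a multiple of $\|\cdot\|^2$. Therefore
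\[
[\chi_a\cL^n\phi]^2\le Ce^{-c_*n}\EV_n[\phi_{a,w}]^2+C_n\|\phi\|^2 .
\]
Now sum over $a$, and apply \eqref{IMS} to the families $(\chi_a)$ and $(\chi_a\circ f_w^{-1})$.
\end{proof}

\subsection{A criterion for ergodicity}
We next show that a bounded number of random words contract enough vectors to span the tangent space.

\begin{lemma}\label{span}
There is an integer $J$ such that the following holds for all large $n$ and all $x$. With probability at least $\frac12$, independent words $w^1,\dots,w^J$ of law $\PP_n$ have the property that every $h\in T_xM$ can be written as
\[
h=\sum_jh_j\qquad\text{with}\qquad\sum_j|A_{w^j}h_j|\le e^{-c_*n/2}|h| .
\]
\end{lemma}

\begin{proof}
For a fixed unit $\xi$, \eqref{mom} and $2s<1$ give $\PP_n(|A_w^{-*}\xi|\le2e^{c_*n/2})\le Ce^{-c_*n/2}$. The unit sphere has an $L^{-n}$-net with at most $CL^{dn}$ points. Choose $J$ with $Jc_*/2>d\log L$. For large $n$, with probability at least $\frac12$, we have $\max_j|A_{w^j}^{-*}\xi|>2e^{c_*n/2}$ on the net. Then $\max_j|A_{w^j}^{-*}\xi|\ge e^{c_*n/2}$ on the whole sphere. This maximum is the support function of the convex hull of the ellipsoids $\{h:|A_{w^j}h|\le1\}$. So the hull contains the ball of radius $e^{c_*n/2}$.
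\end{proof}

\begin{lemma}\label{liou}
Let $u\in H^s$ and $|\lambda|=1$. If $u\circ f_i=\lambda u$ for all $i$, then $u$ is constant.
\end{lemma}

\begin{proof}
For small $t>0$ put
\[
O_t(x)=t^{-d}\int_{B(x,t)}|u(x)-u(y)|\,d\mu(y),\qquad \omega(t)=\int O_t\,d\mu .
\]
By Cauchy--Schwarz, $\omega(t)\le Ct^s[u]$. Averaging the triangle inequality over an intermediate point of $B(p,t)$ gives
\begin{equation}\label{tri}
|u(p)-u(q)|\le C\big(O_{2t}(p)+O_{2t}(q)\big)\qquad\text{if }d(p,q)\le t .
\end{equation}
Put $\theta=8e^{-c_*n/2}$. We claim that there is $C_0$, independent of $n$, such that for large $n$ and some $t_n>0$,
\begin{equation}\label{doub}
\omega(t)\le C_0\,\omega(\theta t)\qquad(0<t\le t_n).
\end{equation}

Write $\eps=\eps_n$, and let $\{x_a\}$ be a maximal $\eps$-separated subset of $M$. In normal coordinates at $x_a$,
\[
\int_{B(x_a,\eps)}O_t\,d\mu\le C\sup_{|h|\le2t}\int_{B_\eps}|u(z+h)-u(z)|\,dz .
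\]
Take words $w^1,\dots,w^J$ with the property of Lemma \ref{span} at $x_a$, and decompose $h$ accordingly. We have $\sum|h_j|\le2L^nt\le\eps/2$ if $t_n$ is small. So the last integral is at most
\[
\sum_j\int_{B_{3\eps/2}}|u(z+h_j)-u(z)|\,dz .
\]
The $j$th integrand does not change if $u$ is replaced by $u\circ f_{w^j}$. By \eqref{psi}, the images of $z+h_j$ and $z$ under $f_{w^j}$ are at distance at most $2|A_{w^j}h_j|\le\theta t/2$. Hence \eqref{tri} yields
\[
\int_{B(x_a,\eps)}O_t\,d\mu\le C\sum_j\int_{B(x_a,2\eps)}O_{\theta t}\circ f_{w^j}\,d\mu .
\]
This holds for a set of $J$-tuples of probability at least $\frac12$. Taking expectations, we may replace the right side by $2CJ\,\EV_n\int_{B(x_a,2\eps)}O_{\theta t}\circ f_w\,d\mu$. The balls $B(x_a,\eps)$ cover $M$, the overlap of their doubles is bounded independently of $n$, and $f_w$ preserves $\mu$. Summing over $a$ proves \eqref{doub}.

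Choose $n$ so that $\theta<1$ and $C_0\theta^s<1$. Then $\omega(t)\le C_0^l\,\omega(\theta^lt)\to0$ as $l\to\infty$. Thus $\omega(t)=0$ for small $t$, and $u$ is constant because $M$ is connected.
\end{proof}

\begin{proof}[Proof of Theorem \ref{crit}]
The operator $\cL$ is bounded on $H^s$ and has norm one on $L^2$, and the inclusion $H^s\subset L^2$ is compact. By Lemma \ref{LY}, there is $N$ such that $[\cL^{lN}\phi]\le2^{-l}[\phi]+C\|\phi\|$ for all $l$. So $\cL$ is power bounded on $H^s$, and its essential spectral radius is less than $1$ by Hennion's theorem \cite{He}. Its spectrum on the unit circle therefore consists of finitely many semisimple eigenvalues.

If $\cL u=\lambda u$ with $|\lambda|=1$, strict convexity of $L^2$ gives $u\circ f_i=\lambda u$ for all $i$. Then $u$ is constant by Lemma \ref{liou}. This proves the spectral gap. By density, $\cL^n\phi\to\int\phi\,d\mu$ in $L^2$ for every $\phi\in L^2$, and ergodicity follows.
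\end{proof}

\section{Random perturbations and separation of trajectories}\label{s4}

In this section and the next, we fix $m\ge2$, $\alpha\in(0,1]$, an IFS $\bff\in\Diff^{1+\alpha}(M,\mu)^m$, and an integer $k_0\ge3$.

\subsection{The perturbation}\label{pert}
Let $X\in\fg$. Since $d\ge2$, we can cut off a primitive of the closed form $\iota_X\,dz$. This gives a divergence free field, linear in $X$, which equals $X$ on $B_3$ and is supported in $B_4$. Let $h_X$ be its time one map. For small $X$ we have $h_X=\exp X$ on $B_2$.

Let $j_0$ be large. For every $j\ge j_0$ choose at most $C2^{jd}$ maps $\psi:B_5\to M$ of the form $\psi(\zeta)=\kappa^{-1}(z_0+2^{-j}\zeta)$, such that the sets $\psi(B_{1/2})$ cover $M$. A \emph{cell} of \emph{level} $j$ and \emph{label} $i\in\{1,\dots,m\}$ is a pair $\fc=(i,\psi)$. Let $(X_\fc)$ be independent and uniformly distributed in the unit ball of $\fg$, and let $\QQ$ be their joint law. With $R=k_0+d+1$ put
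\[
h_\fc=\psi\circ h_{2^{-Rj}X_\fc}\circ\psi^{-1},
\]
extended by the identity. The $C^{k_0}$ distances from the $h_\fc$ of level $j$ to the identity add up to at most $C2^{-2j}$.

Enumerate the cells of label $i$ as $\fc_1,\fc_2,\dots$, by nondecreasing level, and put
\[
g_i=\lim_{l\to\infty}h_{\fc_l}\circ\dots\circ h_{\fc_1}\circ f_i,\qquad \bg=(g_1,\dots,g_m).
\]
The products of the $h_\fc$ converge in $C^{k_0}$, and they stay within $C2^{-j_0}$ of the identity in that norm. For each cell $\fc$ of label $i$ we have a factorisation
\[
g_i=g_\fc^+\circ h_\fc\circ g_\fc^-,
\]
where $g_\fc^\pm$ do not depend on $X_\fc$. Fix a deterministic $L\ge2$ which bounds the Lipschitz constants and the $C^{1+\alpha}$ norms of the $g_i$, the $g_\fc^\pm$, the charts, and their inverses.

Together, the maps of level $j$ move points by $O(2^{-2j})$. Hence:
\begin{equation}\label{core}
\text{for all $i$, $j$ and $p\in M$, some cell $\fc=(i,\psi)$ of level $j$ has }g_\fc^-(p)\in\psi(B_1).
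\end{equation}

From now on, trajectories refer to $\bg$. Constants are deterministic unless stated otherwise. In statements which hold almost surely, the thresholds implicit in ``$n$ large'' and ``$\rho$ small'' may depend on $\bg$.

\subsection{Independent words}
The $t$th \emph{step} of a trajectory has \emph{foot} $(i,x_{t-1})$ if $w_t=i$, and foot $(i,x_t)$ if $w_t=i^{-1}$. A step with foot $(i,p)$ \emph{meets} the cell $\fc=(i,\psi)$ if $g_\fc^-(p)\in\psi(B_5)$. If a step does not meet $\fc$, then changing $X_\fc$ does not affect the germ of that step, nor the germs of its partial compositions.

\begin{defi}
The words $w^1,\dots,w^K$ are \emph{$\rho$-independent at $x$ by time $t$} if their trajectories from $x$ have the following property. For each $l$, one of the first $t$ steps of $w^l$ has a positive letter and a foot $(i,p)$ such that $d(p,p')>\rho$ for every other step of $w^1,\dots,w^l$ with a foot of the form $(i,p')$. We omit $t$ when it is unrestricted.
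\end{defi}

For a Borel set $T\subset\mathcal J_x$ define
\[
|T|_t=\sup_{P,A_0}\Haar\big\{(z,S)\in\sG:\ \|S^{\pm1}\|\le2,\ (P(z),DP(z)SA_0)\in T\big\}.
\]
Here $P$ runs over the volume preserving $C^1$ embeddings of open subsets of $\R^d$ into $M$, and $A_0:T_xM\to\R^d$ runs over the linear maps with $|\det A_0|=1$ and $\|A_0^{\pm1}\|\le L^{t+1}$.

\begin{lemma}\label{size}
\begin{enumerate}
\item If $T=\{(y,A):y\in E\}$, then $|T|_t\le C\mu(E)$.
\item If $T$ is the set of jets with coordinates in $E\subset\sG$, then $|T|_t\le\Haar(E)$.
\item If $v\in\wedge^kT_xM$ is a unit vector, $0<\eps\le1$, and $T=\{(y,A):|{\wedge^k}A\,v|\le\eps\|{\wedge^k}A\|\}$, then $|T|_t\le CL^{2t}\eps^{1/d}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Parts (1) and (2) hold because $P$ preserves volume and $dS$ is bi-invariant.

For (3), fix $z$. Let $v'$ be the unit vector in the direction of ${\wedge^k}A_0\,v$, and let $v''$ be a unit vector most expanded by ${\wedge^k}DP(z)$. The condition defining $T$ implies
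\[
|Q(S)|\le2^kL^{2k(t+1)}\eps,\qquad\text{where }Q(S)=\langle{\wedge^k}S\,v',v''\rangle .
\]
The polynomial $Q$ is homogeneous of degree $k$. It is nonzero because $\wedge^k\R^d$ is an irreducible representation of $SL_d(\R)$. By compactness, its supremum on the ball $\|S\|\le2$ of the space of all matrices is bounded below uniformly in $v',v''$. By the Remez inequality \cite{BG}, the subset of this ball where $|Q|\le\eps'$ has Lebesgue measure at most $C(\eps')^{1/k}$. The Haar measure of a set of matrices of determinant $\pm1$ is proportional to the Lebesgue measure of the cone joining it to $0$. So the admissible $S$ have measure at most $CL^{2t}\eps^{1/k}$. Finally integrate over $z$.
\end{proof}

\begin{lemma}\label{res}
There is $C$ such that, for all small $\rho$, all $x$, $K$, $t$, all words $w^1,\dots,w^K$ and all Borel $T\subset\mathcal J_x$, the $\QQ$-probability that the words are $\rho$-independent at $x$ by time $t$, and that $j_xg_{w^l}\in T$ for all $l$, is at most
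$(t\rho^{-C}|T|_t)^K$.
\end{lemma}

\begin{proof}
Choose a level $j$ with $2^j\le C/\rho$ whose sets $\psi(B_5)$ have diameter at most $\rho/L$. By \eqref{core}, on our event there are times $t_l\le t$ and cells $\fc_l=(i_l,\psi_l)$ of level $j$ such that, for each $l$, the following event $E_l$ occurs:
\begin{itemize}
\item step $t_l$ of $w^l$ has letter $i_l$, and its foot $(i_l,p)$ satisfies $g^-_{\fc_l}(p)\in\psi_l(B_1)$;
\item no other step of $w^l$ meets $\fc_l$, and no step of $w^l$ meets any $\fc_{l'}$ with $l'>l$;
\item $j_xg_{w^l}\in T$.
\end{itemize}
There are at most $(Ct\rho^{-d})^K$ choices of times and cells. Fix one. We may assume that its cells are distinct, since otherwise $\bigcap E_l$ is empty. The event $E_l$ does not depend on $X_{\fc_{l'}}$ for $l'>l$. Integrating successively over $X_{\fc_K},\dots,X_{\fc_1}$, we see that it suffices to bound the probability of $E_l$, given all parameters except $X=X_{\fc_l}$, by $\rho^{-C}|T|_t$.

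Let $F_-$ and $F_+$ be the parts of the composition $g_{w^l}$ before and after the factor $h_{\fc_l}$ of step $t_l$, both computed with $X=0$. On $E_l$, the germ of $g_{w^l}$ at $x$ is $F_+\circ h_{\fc_l}\circ F_-$, and $F_-(x)\in\psi_l(B_1)$. Let $\kappa$ be the chart defining $\psi_l$. Then
\[
j_xg_{w^l}=(P(z),DP(z)SA_0),\qquad P=F_+\circ\kappa^{-1},\quad A_0=D(\kappa\circ F_-)(x),
\]
where $(z,S)$ is the jet of $\kappa h_{\fc_l}\kappa^{-1}$ at $\kappa F_-(x)$. Only $(z,S)$ depends on $X$. It is obtained from $\exp(2^{-Rj}X)$ by a right translation in $\sG$, followed by an affine rescaling of $z$ with ratio $2^{-j}$. So $\|S^{\pm1}\|\le2$, and the law of $(z,S)$ has density at most $C2^{j(Rd_*+d)}\le\rho^{-C}$ with respect to Haar measure.
\end{proof}

\subsection{Almost closed loops}

\begin{lemma}\label{loops}
There is $\beta\ge2$ such that almost surely the following holds for all small $\rho$. There are no point $x$ and words $u,v$ of length at most $\log(1/\rho)$ which are $\rho$-independent at $x$ and satisfy $d(g_ux,x)\le\rho^\beta$ and $d(g_vx,x)\le\rho^\beta$.
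\end{lemma}

\begin{proof}
Let $\tau$ be a negative power of $2$, let $n=\lfloor\log(1/\tau)\rfloor$, and fix a $\tau^\beta L^{-n}$-net of $M$. Suppose that such $x,u,v$ exist for some $\rho\in(\tau,2\tau]$. Then $u,v$ are $\tau/2$-independent at the nearest net point, and both move that point by at most $(2^\beta+2)\tau^\beta$. There are at most $C\tau^{-\beta d-C}$ choices for the net point and the two words. By Lemmas \ref{size}(1) and \ref{res}, each choice has probability at most $C_\beta\tau^{2\beta d-C}$. The constants $C$ do not depend on $\beta$. For large $\beta$ the total is summable over $\tau$, and the Borel--Cantelli lemma applies.
\end{proof}

In the rest of this section we fix a sample $\bg$ satisfying Lemma \ref{loops}. We first remove the independence assumption, at the price of a much smaller scale.

\begin{lemma}\label{tangle}
There is $C_1\geq 1$ such that the following holds for large $\ell$ and all $x$. Any two elements $u,v$ of the free group, of length at most $\ell$, which both move $x$ by at most $\delta=\exp(-e^{C_1\ell})$, commute.
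\end{lemma}

\begin{proof}
Consider the $N\le2\ell+2$ points of the two trajectories from $x$, counted with multiplicity. For $0\le j\le N$ put $\delta_j=\delta^{(2\beta)^{-j}}$, and take the equivalence relation generated by the pairs at distance at most $\delta_j$. These relations increase with $j$, so two consecutive ones coincide, say for $j$ and $j+1$. Put $\rho=\delta_{j+1}$. Each class has diameter at most $N\rho^{2\beta}$, and distinct classes are more than $\rho$ apart. With $C_1=1+4\log(2\beta)$ we have $\log(1/\rho)\ge e^\ell$.

Let $\Gamma$ be the graph whose vertices are the classes, with an edge labelled $i$ from $[p]$ to $[g_ip]$ whenever $(i,p)$ is a foot of a step of $u$ or $v$. Edges with the same label and endpoints are identified. Since $LN\rho^{2\beta}<\rho$, distinct edges with the same label have distinct origins. The graph is connected, and $u,v$ are read along closed paths at $[x]$.

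Suppose that $u,v$ do not commute. Then $\pi_1(\Gamma)$ is not cyclic, so there are two edges $e_1,e_2$ outside a spanning tree. Let $u^l$ be the word read along the closed path at $[x]$ which follows the tree, crosses $e_l$ positively, and returns in the tree. Its length is at most $2N$. By induction along the path, its true trajectory from $x$ stays within $(2L)^{2N}N\rho^{2\beta}\le\rho^{3\beta/2}$ of the classes visited. Hence $u^1,u^2$ are $\rho/2$-independent at $x$, by the steps crossing $e_1$ and $e_2$. Both move $x$ by at most $(\rho/2)^\beta$. This contradicts Lemma \ref{loops}.
\end{proof}

Put
\[
\ell(\rho)=\Big\lfloor\frac{\log\log(1/\rho)}{4C_1}\Big\rfloor,\qquad c_0=\frac1{10C_1},\qquad \pi(\rho)=(\log(1/\rho))^{-c_0}.
\]
For a uniformly random positive word, let $\mathcal F_t$ be the $\sigma$-algebra generated by the first $t$ letters.

\begin{lemma}\label{short}
Let $\rho$ be small, $\ell=\ell(\rho)$, $t\ge\ell$ and $0\le t'<t$. For all $x,y\in M$, each of the events $d(x_t,y)\le\rho$ and $d(x_t,x_{t'})\le\rho$ has probability at most $\pi(\rho)$, conditionally on $\mathcal F_{t-\ell}$.
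\end{lemma}

\begin{proof}
By the Markov property we may assume $t=\ell$. Indeed, if $t'<t-\ell$, the second event is an instance of the first. Let $E$ be the set of elements of the free group of length at most $2\ell$ which move $x$ by at most $2L^\ell\rho$. We have $2L^\ell\rho\le\exp(-e^{2C_1\ell})$. By Lemma \ref{tangle}, $E$ generates an abelian, hence cyclic, subgroup. Thus $\#E\le4\ell+1$.

If $w$ and $w^0$ both belong to the first event, then $w(w^0)^{-1}\in E$. So that event contains at most $\#E$ words.

If $w$ belongs to the second event, write $w=w'w''$ with $w'$ of length $t'$. Then $\gamma=w'w''(w')^{-1}\in E$. For large $j$, the reduced form of $\gamma^j=w'(w'')^j(w')^{-1}$ begins with $w$, because $w'(w'')^j$ is positive. So $\gamma$ determines $w$, and this event also contains at most $\#E$ words. Finally, $(4\ell+1)m^{-\ell}\le\pi(\rho)$.
\end{proof}

\subsection{Isolated times}
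Let $w$ be a positive word of length $n$, and let $Y\subset M$ be finite. A time $t\in[0,n-1]$ is \emph{$(\rho,Y)$-isolated} if $x_t$ is more than $\rho$ away from $Y$ and from every $x_{t'}$ with $t'\in[0,n-1]$, $t'\ne t$. It is \emph{stale} if $x_t$ is within $2\rho$ of $Y\cup\{x_0,\dots,x_{t-1}\}$.

\begin{lemma}\label{LD}
Let $1\le b\le n/4$ and $q\le1/16$. Suppose that each $t\in[b,n-1]$ is stale with probability at most $q$, conditionally on $\mathcal F_{t-b}$. Then the probability that no time is $(\rho,Y)$-isolated is at most $b(16q)^{n/4b}$.
\end{lemma}

\begin{proof}
The points at non-stale times are more than $2\rho$ apart, so each point at a stale time is within $\rho$ of at most one of them. If fewer than $n/2$ times are stale, some non-stale time is therefore isolated. Otherwise, some residue class modulo $b$ contains at least $n/4b$ stale times in $[b,n-1]$, out of at most $n/b$ times. By successive conditioning, this has probability at most $b\,2^{n/b}q^{n/4b}$.
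\end{proof}

\begin{prop}\label{iso}
There are $c_2>0$ and integers $b_n=O(\log n)$ such that the following holds for large $n$, with $\rho=e^{-\sqrt n}$. For every $x$ and every $Y$ with $\#Y\le n^2$:
\begin{enumerate}
\item some time is $(\rho,Y)$-isolated, with $\PP_n$-probability at least $1-e^{-c_2n}$;
\item the time $b_n$ is $(\rho,Y)$-isolated, with $\PP_n$-probability at least $1-n^{-c_2}$.
\end{enumerate}
\end{prop}

\begin{proof}
\emph{Step 1.} Put $a=3/c_0$. We show that there is $c_1>0$ such that, for large $n$ and all $x,y$,
\begin{equation}\label{boot}
\PP_n\big(d(g_wx,y)\le\exp(-2\beta n^a)\big)\le e^{-c_1n}.
\end{equation}
In this step let $\rho=\exp(-n^a)$, so that $\pi(2\rho)\le n^{-2}$. If $\#Y\le2n$, Lemma \ref{short} allows us to apply Lemma \ref{LD} with $b=\ell(2\rho)\le C\log n$ and $q=3/n$. So the probability of having no $(\rho,Y)$-isolated time is at most $e^{-c_1n}$, for some $c_1>0$.

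Suppose that \eqref{boot} fails. Then we can choose $w^1,w^2,w^3$ successively in the event of \eqref{boot}, so that each has a $(\rho,Y)$-isolated time, where $Y$ consists of the points $x_0,\dots,x_{n-1}$ of the trajectories already chosen. Consider the words $w^2(w^1)^{-1}$ and $w^3(w^1)^{-1}$. The second halves of their trajectories follow that of $w^1$ backwards, within $2L^n\rho^{2\beta}\le(\rho/2)^\beta$. So these two words are $\rho/2$-independent at $x$ and move $x$ by at most $(\rho/2)^\beta$. Their length is $2n\le\log(1/\rho)$. This contradicts Lemma \ref{loops}.

\emph{Step 2.} Now let $\rho=e^{-\sqrt n}$. Take $b=b_n=\lceil C\log n\rceil$, with $C$ so large that $b\ge\ell(2\rho)$ and $e^{-c_1b}\le n^{-4}$. For large $n$ we have $2\rho\le\exp(-2\beta b^a)$. Let $t\ge b$, and condition on $\mathcal F_{t-b}$. By \eqref{boot} with $b$ in place of $n$, the point $x_t$ is within $2\rho$ of a given point of $Y\cup\{x_0,\dots,x_{t-b}\}$ with probability at most $n^{-4}$. By Lemma \ref{short}, it is within $2\rho$ of a given $x_{t'}$, $t-b<t'<t$, with probability at most $\pi(2\rho)\le n^{-c_0/3}$.

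Thus $t$ is stale with conditional probability at most
\[
q=(n^2+n)n^{-4}+bn^{-c_0/3}\le n^{-c},
\]
and Lemma \ref{LD} gives (1). The same two estimates show that some later point comes within $\rho$ of $x_b$ with probability at most $bn^{-c_0/3}+n^{-3}$. Adding the probability that $b$ is stale gives (2).
\end{proof}

\section{Non-concentration and growth}\label{s5}

The main result of this section is the following.

\begin{prop}\label{exp}
Almost surely, $\bg$ is $k$-expanding for all $1\le k\le d-1$.
\end{prop}

\subsection{Non-concentration of jets}
Put $c_3=c_2/d_*$.

\begin{prop}\label{nc}
Almost surely, the following holds for large $n$, with $\delta=e^{-c_3n}$.
\begin{enumerate}
\item For all $x,y\in M$, we have $\PP_n(d(g_wx,y)\le\delta)\le e^{C\sqrt n}\delta^d$.
\item For all charts $\kappa,\kappa'$, all $x\in M_\kappa$ and all $\gamma\in\sG$, the $\PP_n$-probability that $g_wx\in M_{\kappa'}$ and that $j_xg_w$ has coordinates in $\gamma U_\delta$ is at most $e^{C\sqrt n}\delta^{d_*}$.
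\item Uniformly in $x\in M$ and unit $v\in\wedge^kT_xM$, as $n\to\infty$,
\[
\EV_n\log|{\wedge^k}Dg_w(x)v|\ge\EV_n\log\|{\wedge^k}Dg_w(x)\|-o(n).
\]
\end{enumerate}
\end{prop}

\begin{proof}
For each $n$, let $\mathcal T_n$ be a deterministic family of at most $e^{Cn}$ pairs $(x,T)$ with $T\subset\mathcal J_x$. We claim that almost surely, for large $n$ and all $(x,T)\in\mathcal T_n$, the number $p=\PP_n(j_xg_w\in T)$ satisfies
\begin{equation}\label{two}
p\le e^{C\sqrt n}|T|_n+e^{-c_2n}\qquad\text{and}\qquad p\le e^{C\sqrt n}|T|_{b_n+1}+n^{-c_2}.
\end{equation}

Let $(t,\eps)$ be either $(n,e^{-c_2n})$ or $(b_n+1,n^{-c_2})$. Let $Z$ be the proportion of $n$-tuples of positive words of length $n$ which are $e^{-\sqrt n}$-independent at $x$ by time $t$ and have all their jets in $T$. By Lemma \ref{res}, the $\QQ$-expectation of $Z$ is at most $(e^{C\sqrt n}|T|_t)^n$. By Markov's inequality and the Borel--Cantelli lemma, almost surely $Z\le(e^{C\sqrt n}|T|_t)^n$ for large $n$ and all pairs in $\mathcal T_n$, with a larger $C$. On the other hand, choose the $n$ words one at a time, and apply Proposition \ref{iso} with $Y$ made of the feet of the words already chosen. This gives $Z\ge(p-\eps)^n$ whenever $p\ge\eps$. The claim follows by taking $n$th roots.

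We have $\|Dg_w^{\pm1}\|\le L^n$, and the $\alpha$-H\"older constant of $Dg_w$ is at most $e^{Cn}$. So all the quantities in the statement can be approximated, with any prescribed exponentially small error, by using a net of at most $e^{Cn}$ base points $x$.

For (1), use such a net and the balls of radius $3\delta$ about the points of a $\delta$-net. For (2), note that the possible coordinates of the jets are covered by $e^{Cn}$ left translates $\gamma_iU_\delta$, and that replacing $x$ by a net point multiplies the coordinates on the right by an element of $U_\delta$. Use the sets $\gamma_iU_{C\delta}$. In both cases we conclude by Lemma \ref{size} and the first bound in \eqref{two}, since $e^{-c_2n}=\delta^{d_*}\le\delta^d$.

For (3), use a net of pairs $(x,v)$ and the sets of Lemma \ref{size}(3) with $\eps=2e^{-n^{2/3}}$. Since $b_n=O(\log n)$, the second bound in \eqref{two} shows that, uniformly in all $(x,v)$,
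\[
\PP_n\big(|{\wedge^k}Dg_w(x)v|\le e^{-n^{2/3}}\|{\wedge^k}Dg_w(x)\|\big)\to0 .
\]
On this exceptional event the two logarithms differ by at most $Cn$.
\end{proof}

\subsection{Stationary measures with vanishing exponents}

\begin{prop}\label{zero}
If $\bg$ satisfies Proposition \ref{nc}(2), then every ergodic stationary measure has a nonzero Lyapunov exponent.
\end{prop}

\begin{proof}
Suppose that the exponents of $\nu$ all vanish, and let $\hat\nu$ be given by Theorem \ref{IP}. In this proof constants may depend on $\hat\nu$ and on the point chosen below, but not on $n$.

Choose a $\nu$-typical point $x$ and a chart $\kappa$ with $x\in M_\kappa$. We work in this chart, translated so that $x=0$. Then $\frac1n\log\|Dg_{w_1\cdots w_n}(x)^{\pm1}\|\to0$ for almost every infinite word. Also $\nu(B_\eta)\ge\eta^{d+1}$ for small $\eta$, since every finite measure on $\R^d$ has upper pointwise dimension at most $d$ almost everywhere. Put
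\[
a=3/\alpha,\qquad \delta=e^{-c_3n},\qquad \sigma=\delta^{1/(2a+2)} .
\]
Fix $\eps>0$, small compared with $c_3/(2a+2)$.

\emph{Step 1: many words are almost affine.} For large $n$ there are a chart $\kappa'$ and a set $W$ of words with $\PP_n(W)\ge c$, such that each $w\in W$ satisfies
\[
g_wx\in M_{\kappa'},\qquad \|Dg_{w_1\cdots w_t}(x)^{\pm1}\|\le e^{\eps n}\quad(t\le n).
\]
Let $\gamma_w\in\sG$ be the coordinates of $j_xg_w$. Write $\kappa'\circ g_w=\gamma_w\circ N_w$, so that $N_w(0)=0$. We claim that
\begin{equation}\label{dist}
\|DN_w-I\|\le\sigma^2\quad\text{on }B_{10\sigma^a}.
\end{equation}
Indeed, choose charts along the trajectory of $x$. Let $A_t(z)$ be the derivative at $z$ of the first $t$ steps, and let $\Delta_t=A_t(0)^{-1}A_t(z)$. As long as $\|\Delta_t\|\le2$ on the ball, the trajectories of $z$ and $0$ are within $Ce^{\eps n}|z|$ at time $t$. Hence $\Delta_{t+1}=(I+E_t)\Delta_t$ with $\|E_t\|\le Ce^{3\eps n}|z|^\alpha$. By induction, $\|\Delta_n-I\|\le Cne^{3\eps n}\sigma^3\le\sigma^2$. Since $DN_w=\Delta_n$, this proves \eqref{dist}.

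\emph{Step 2: rescaling the measure.} For large $n$ there is $\eta\in[\sigma^{2a},\sigma^a]$ with $\nu(B_{3\eta})\le3^{2d+3}\nu(B_\eta)$. Otherwise we would have $\nu(B_{\sigma^{2a}})\le C\sigma^{a(2d+3)}$, contrary to the choice of $x$. Restrict $\hat\nu/\nu(B_\eta)$ to $B_{3\eta}\times\R P^{d-1}$ and dilate the first factor by $1/\eta$. This gives a measure $\nu_n$ on $B_3\times\R P^{d-1}$ of bounded mass. Along a subsequence, the $\nu_n$ converge vaguely to a measure $\nu_\infty$ which gives mass at least $1$ to $\overline{B_1}\times\R P^{d-1}$.

Every $X\in\fg$ lifts to a vector field on $\R^d\times\R P^{d-1}$. We claim that there are $\phi\in C_c^\infty(B_2\times\R P^{d-1})$ and $X\in\fg$ with $\int X\phi\,d\nu_\infty\ne0$. If not, the constant fields show that, over $B_2$, the measure $\nu_\infty$ is the product of Lebesgue measure and a nonzero finite measure on $\R P^{d-1}$. The linear fields then show that the second factor is $SL_d(\R)$-invariant. No such measure exists for $d\ge2$.

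Fix this $\phi$. Along the subsequence, the linear forms
\[
\Lambda_n(X)=\int X\phi\,d\nu_n
\]
on $\fg$ have norms bounded away from $0$ and $\infty$.

\emph{Step 3: a box containing many jets.} The automorphism $\Theta(z,S)=(\eta z,S)$ of $\sG$ multiplies Haar measure by $\eta^d$. Put $V=\Theta(U_{\sigma/3})$. Then $V=V^{-1}$ and $V^2\subset\Theta(U_\sigma)$. By Fubini's theorem,
\[
\int_\sG\PP_n(w\in W,\ \gamma_w\in\gamma V)\,d\gamma=\PP_n(W)\Haar(V)\ge c\,\eta^d\sigma^{d_*}.
\]
The integrand is supported in a set of Haar measure at most $e^{C_d\eps n}$, where $C_d$ depends only on $d$. Hence there is $w^0\in W$ such that the set $W'=\{w\in W:\gamma_w\in\gamma_{w^0}\Theta(U_\sigma)\}$ satisfies
\begin{equation}\label{low}
\PP_n(W')\ge c\,e^{-C_d\eps n}\eta^d\sigma^{d_*}.
\end{equation}

\emph{Step 4: these jets lie in a thin slab.} For $w\in W'$ write $\gamma_{w^0}^{-1}\gamma_w=\Theta(\exp X_w)$ with $|X_w|\le\sigma$. On $B_{3\eta}$ we have
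\[
g_{w^0}^{-1}\circ g_w=N_{w^0}^{-1}\circ\Theta(\exp X_w)\circ N_w .
\]
By \eqref{dist}, after dilation by $1/\eta$ this diffeomorphism is $O(\sigma^2)$-close to $\exp X_w$ in the $C^1$ norm on $B_3$. In particular, it maps $B_3$ onto a set containing $B_2$. Its lift $\hat g$ to the projective bundle preserves the dilated measure $\hat\nu$. Taylor's formula gives
\[
0=\int(\phi\circ\hat g-\phi)\,d\nu_n=\Lambda_n(X_w)+O(\sigma^2).
\]
So $X_w$ belongs to the slab $\Sigma=\{X:|X|\le\sigma,\ |\Lambda_n(X)|\le C\sigma^2\}$.

Since $\delta\le\eta\sigma^2$, we have $\Theta^{-1}(U_\delta)\subset U_{C\sigma^2}$. As $\|\Lambda_n\|\ge c$, it follows that
\[
\Haar\big(\Theta(\exp\Sigma)\,U_\delta\big)\le C\eta^d\sigma^{d_*+1}.
\]
Take a maximal disjoint family of sets $\gamma U_{\delta/3}$ with $\gamma\in\Theta(\exp\Sigma)$. It has at most $C\eta^d\sigma^{d_*+1}\delta^{-d_*}$ members, and the corresponding sets $\gamma U_\delta$ cover $\Theta(\exp\Sigma)$. Proposition \ref{nc}(2) now gives
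\[
\PP_n(W')\le e^{C\sqrt n}\eta^d\sigma^{d_*+1}.
\]
Comparing with \eqref{low}, we get $\sigma\ge e^{-C_d\eps n-C\sqrt n}$. For large $n$ this contradicts the choice of $\eps$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{exp}]
Let $\bg$ satisfy Proposition \ref{nc}, and suppose that it is not $k$-expanding. For each $n$ choose a unit vector $v_n\in\wedge^kT_{x_n}M$ with $\EV_n\log|{\wedge^k}Dg_w(x_n)v_n|\le0$. Consider the induced random walk on the unit sphere bundle of $\wedge^kTM$, started at $v_n$, and average its distributions at times $0,\dots,n-1$. Take a weak limit, and then a suitable ergodic component. We obtain an ergodic stationary measure $\tilde\nu$ with
\[
\chi:=\int\EV_1\log|{\wedge^k}Dg_w(x)v|\,d\tilde\nu(x,v)\le0 .
\]
Its projection $\nu$ to $M$ is ergodic and stationary. By stationarity and Proposition \ref{nc}(3),
\[
n\chi=\int\EV_n\log|{\wedge^k}Dg_w(x)v|\,d\tilde\nu\ge\int\EV_n\log\|{\wedge^k}Dg_w(x)\|\,d\nu-o(n).
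\]
By \eqref{lyap}, $\chi\ge\lambda_1+\dots+\lambda_k$. This sum is positive by Proposition \ref{zero}, a contradiction.
\end{proof}

\section{Proof of the main theorems}\label{s6}

We first record an approximation principle. Let $\mathcal O$ be an open subset of $\Diff^1(M,\mu)^m$. Suppose that for all $\alpha$, $\bff$, $k_0$ and all large $j_0$, the random IFS $\bg$ of Section \ref{pert} belongs to $\mathcal O$ almost surely. Then $\mathcal O\cap\Diff^r(M,\mu)^m$ is $C^r$ dense for every $r\in[1,\infty]$.

To see this, let $r>1$, and fix $\bff\in\Diff^r(M,\mu)^m$ and a $C^r$ neighbourhood of it. If $k_0$ and then $j_0$ are large, every finite truncation of the products defining $\bg$ lies in this neighbourhood. The truncations converge to $\bg$ in $C^1$, so almost surely they eventually belong to $\mathcal O$. The case $r=1$ follows from the case $r=\infty$, because $\Diff^\infty(M,\mu)$ is dense in $\Diff^1(M,\mu)$ by Avila's theorem \cite{Av}.

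\begin{proof}[Proof of Theorem \ref{main}]
Let $\mathcal O\subset\Diff^1(M,\mu)^m$ be the open set of systems which are $k$-expanding for all $1\le k\le d-1$. By Proposition \ref{exp} and the principle above, $\mathcal U=\mathcal O\cap\Diff^r(M,\mu)^m$ is $C^r$ dense. Every element of $\mathcal O$ is coexpanding. So Theorem \ref{crit} gives (2) and the spectral gap on $H^s$.

If $r\in\N\cup\{\infty\}$, inversion is a homeomorphism of $\Diff^r(M,\mu)$. We may then shrink $\mathcal U$, keeping it $C^1$ open and $C^r$ dense, so that also $(f_1^{-1},\dots,f_m^{-1})\in\mathcal O$. The Markov operator of this tuple is the adjoint of $\cL$. Hence $\cL$ has a spectral gap on both $H^s$ and $H^{-s}$ for small $s>0$. As in \cite{DD}, interpolation gives a spectral gap on $L^2$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{min}]
Let $\bg$ satisfy Propositions \ref{exp} and \ref{nc}, and let $\cL$ be its Markov operator. Let $\phi$ be Lipschitz with $\int\phi\,d\mu=0$. For large $n$ put
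\[
\delta=e^{-c_3n},\qquad n'=\Big\lfloor\frac{c_3n}{2\log L}\Big\rfloor,\qquad F=\cL^{n'}\phi .
\]
Then $\Lip(F)\le\delta^{-1/2}\Lip(\phi)$, so for every $y$,
\[
|F(y)|\le C\delta^{-d}\int_{B(y,\delta)}|F|\,d\mu+\delta^{1/2}\Lip(\phi).
\]
Take $y=g_wx$ and average over the words of length $n$. By Fubini's theorem and Proposition \ref{nc}(1),
\[
\sup_x|\cL^{n+n'}\phi(x)|\le Ce^{C\sqrt n}\|F\|_{L^1}+\delta^{1/2}\Lip(\phi).
\]
By Theorem \ref{crit}, $\|F\|_{L^1}$ is exponentially small in $n$. So the right side tends to zero.

For such a $\phi$ and an integer $l\ge1$, let $\mathcal O_{\phi,l}$ be the open set of systems for which $\sup|\cL^n\phi|<1/l$ for some $n$. This inequality then holds for all larger $n$. We have shown that $\bg\in\mathcal O_{\phi,l}$ almost surely, so $\mathcal O_{\phi,l}$ is $C^r$ dense. Intersect these sets over all $l$ and over a countable family of $\phi$ which is uniformly dense among the continuous functions of mean zero. On the resulting residual set, $\cL^n\phi\to\int\phi\,d\mu$ uniformly for every continuous $\phi$. Integrating against a stationary measure shows that this measure is $\mu$. Taking a nonzero $\phi\ge0$ supported in a given open set shows that every orbit enters that set.
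\end{proof}

\end{document}
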